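\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{asp}[thm]{Assumption}
\newtheorem{Condition}[thm]{Condition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\RR{\mathbb{R}}
\newcommand\EE{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\un{\mathbf{1}}
\newcommand\cB{\mathcal{B}}
\newcommand\cE{\mathcal{E}}
\newcommand\cI{\mathcal{I}}
\newcommand\sT{\mathsf{T}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[Variance bounds beyond $n/\log n$]{Variance bounds beyond $n/\log n$ for Gaussian and classical first passage percolation}
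\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth Gaussian field defines a first passage pseudometric $T$ on $\RR^d$. Dewan proved that, for rapidly decaying correlations, the variance of $T(0,x)$ is at most $|x|$ times a positive power of $\log|x|$. We improve this to $C|x|^{1-c/\log\log|x|}$, which is $o(|x|/\log^k|x|)$ for every $k$, in all dimensions $d\geq2$ and under weaker hypotheses. No symmetry, positive association or curvature of the limit shape is used. The same bound holds for classical first passage percolation on $\ZZ^d$ with light-tailed weights, where it improves on the $|x|/\log|x|$ bound of Benjamini, Kalai and Schramm. The Bargmann-Fock field is covered whenever its time constant is positive.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{The models}

\paragraph{\bf Classical FPP}
In first passage percolation (FPP), which goes back to Hammersley and Welsh \cite{HW}, the edges of $\ZZ^d$ carry i.i.d.\ weights $t_e\geq0$, and $T(0,x)$ is the least total weight of a path from $0$ to $x$. Suppose that $\PP[t_e=0]$ is below the bond percolation threshold $p_c(d)$. Kesten \cite{K93} proved that $\Var T(0,x)\leq C|x|$ for square integrable weights, and asked for a bound of order $|x|^{1-\eps}$. Benjamini, Kalai and Schramm \cite{BKS} obtained $C|x|/\log|x|$ for two-valued weights, and this was extended to general laws in \cite{BR,DHS}. As far as we know, it has remained the best unconditional bound valid in all directions; see the recent accounts in \cite{BSS,AB}.
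\medskip

\paragraph{\bf Gaussian FPP}
Dewan and Gayet \cite{DG} studied a continuous counterpart, in which the cost of moving through a point is a function of a stationary Gaussian field $f=q\star W$, where $W$ is the white noise on $\RR^d$. The main example is the \emph{Bargmann-Fock field}, whose covariance is $e^{-\|u-v\|_2^2/2}$ and whose kernel $q(u)$ is a multiple of $e^{-\|u\|_2^2}$. In this model the range of dependence is infinite, the cost vanishes on an excursion set of $f$, and it may be a discontinuous function of $f$. In this paper we go below $|x|/\log|x|$ in both models, by a single argument.

\subsection{Previous results}
Throughout, $d\geq 2$, $|\cdot|$ is the sup norm and $\cB_r=[-r,r]^d$.

\begin{defn}\label{d:T}
Let $\psi:\RR\to\RR_+$ be non-decreasing, with at most polynomial growth, and let $\ell\in\RR$. Given a continuous field $f$ and compact sets $A,B$, let
$$T(A,B):=\inf_\gamma\int_\gamma\psi(f+\ell),$$
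where $\gamma$ ranges over the piecewise affine paths from $A$ to $B$, and the integral is with respect to Euclidean length.
\end{defn}

In \cite{D}, $\psi$ is also required to grow at most linearly and to vanish exactly on $(-\infty,0]$; the model cases are $\un_{(0,\infty)}$ and $\max(\cdot,0)$. We call \emph{the setting of \cite{D}} these requirements together with \cite[Assumption 2.6]{D} for a decay exponent $\alpha>1$. This is Assumption \ref{a:field} below with $\alpha>1$, along with further regularity and symmetry conditions on $q$. Let $\ell_c$ be the critical level for the percolation of $\{f\geq-\ell\}$.

\begin{thm}[\cite{DG}, as recalled in {\cite[Theorem 1.3]{D}}]\label{t:DG}
In the setting of \cite{D}, the time constant $\mu(x)=\lim T(0,nx)/n$ exists and is either zero or a norm. It is a norm if $q\geq0$ and $\ell>-\ell_c$. When it is a norm, there is a convex body $\mathcal K$, containing $0$ in its interior, such that for each $\eps>0$, almost surely for all large $t$,
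$$(1-\eps)t\mathcal K\subset\{u:T(0,u)\leq t\}\subset(1+\eps)t\mathcal K.$$
\end{thm}

The theorem we improve is the following.

\begin{thm}[{\cite[Theorem 2.11]{D}}]\label{t:D}
In the setting of \cite{D}, suppose that for some $a>0$,
\begin{equation}\label{e:old}
\PP[T(\partial\cB_1,\partial\cB_R)\leq aR]=o(R^{-2d}).
\end{equation}
Then $\Var T(0,x)\leq C_\eps|x|(\log|x|)^{1/\alpha+\eps}$ for all $\eps>0$ and $|x|\geq2$.
\end{thm}

Since then, Kesten's question has been answered for some \emph{isotropic} models. Basu, Sidoravicius and Sly \cite{BSS} in the plane, then Armstrong and Bou-Rabee \cite{AB} in every dimension, obtained $\Var T(0,x)\leq C|x|^{1-\eps}$ for rotationally invariant costs of finite range which are bounded away from $0$ and $\infty$. A lattice version is announced in \cite{AB}, under a curvature hypothesis that is not known for any weight distribution. Where they apply, these bounds are stronger than ours. They do not cover the setting of \cite{D}, and their proofs depend on the curvature of the limit shape.

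\section{Main results}
\subsection{Definitions and Assumptions}

\begin{asp}\label{a:field}
The field is $f=q\star W$, where $q$ is $\mathcal C^1$ and:
\begin{enumerate}[(a)]
\item for some $\alpha,C>0$ and all $t\geq0$, $\ \big(\int_{|u|\geq t}(q^2+|\nabla q|^2)\big)^{1/2}\leq Ce^{-t^\alpha}$ (so that $q\in L^1$);
\item $\int q\neq0$.
\end{enumerate}
\end{asp}

We replace \eqref{e:old} by a condition with no rate of convergence.

\begin{Condition}\label{c:cross}
There is an integer $\lambda\geq2$ such that $\PP[T(\cB_R,\partial\cB_{\lambda R})<1]\to0$ as the integer $R$ tends to infinity.
\end{Condition}

\begin{rem}\label{r:cond}
Condition \ref{c:cross} follows from \eqref{e:old}, with $\lambda=2$. Indeed, a path from $\cB_R$ to $\partial\cB_{2R}$ joins $z+\partial\cB_1$ to $z+\partial\cB_R$ for one of the $(2R+1)^d$ integer points $z$ of $\cB_R$.

It also holds whenever $\mu$ is a norm in Theorem \ref{t:DG}. Indeed, for suitable $C$ and $\lambda$, with probability tending to $1$, we have $T(0,\cdot)\leq CR$ on $\cB_R$ and $T(0,\cdot)>CR+1$ on $\partial\cB_{\lambda R}$.
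\end{rem}

Both the Gaussian and the classical model will be compared with models of the following kind. We call the points of $\ZZ^d$ \emph{sites}.

\begin{defn}\label{d:local}
Consider a graph with vertex set $M^{-1}\ZZ^d$, for some integer $M\geq1$, which is invariant under translations by $\ZZ^d$ and whose edges join points at distance at most $1$. Let $\omega=(\omega_z)_{z\in\ZZ^d}$ be i.i.d.\ with values in a finite set, let $\tau_e(\omega)\geq0$ be edge weights, and let $\sT(u,v)$ be the infimum of the weights of the paths from $u$ to $v$. This is a \emph{local model of size $L\geq2$} if, for every configuration $\omega$:
\begin{enumerate}[label=\textup{(L\arabic*)}]
\item $\tau_{e+y}(\omega)=\tau_e(\omega_{\cdot+y})$ for all $y\in\ZZ^d$;
\item $\tau_e$ depends only on the sites which are within distance $L$ of both ends of $e$;
\item $|u-v|/L-1\leq\sT(u,v)\leq L(|u-v|+1)$ for all vertices $u,v$.
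\end{enumerate}
\end{defn}

\paragraph{\bf Notations}
For a set $S$ of sites, $\EE_S$ and $\PP_S$ integrate over $(\omega_z)_{z\in S}$ with the other variables held fixed, and $\Delta_SX:=X-\EE_SX$. The $L^r$ norm of a random variable $X$ is $\|X\|_r$. The classical inequalities we use are stated in the appendix.

\subsection{Statements}
In the statements below, $c>0$ is a universal constant.

\begin{thm}\label{t:main}
Let $f$ satisfy Assumption \ref{a:field}, let $T$ be as in Definition \ref{d:T}, and suppose that Condition \ref{c:cross} holds. Then there is $C>0$ such that for all $|x|\geq16$,
\begin{equation}\label{e:main}
\Var T(0,x)\leq C|x|\exp\Big(-c\,\frac{\log|x|}{\log\log|x|}\Big).
\end{equation}
\end{thm}

By Remark \ref{r:cond}, this applies under the hypotheses of Theorem \ref{t:D}, and it also gives:

\begin{cor}
In the setting of \cite{D}, \eqref{e:main} holds whenever the time constant is not zero. In particular it holds for the Bargmann-Fock field at every level $\ell>-\ell_c$.
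\end{cor}

\begin{thm}\label{t:lattice}
In classical FPP on $\ZZ^d$, suppose that $\PP[t_e=0]<p_c(d)$ and $\EE\exp(t_e^\alpha)<\infty$ for some $\alpha>0$. Then \eqref{e:main} holds for some $C>0$ and all $x\in\ZZ^d$ with $|x|\geq16$.
\end{thm}

Both theorems are deduced from the next one.

\begin{thm}\label{t:local}
For each $\beta>0$ there is $N_0=N_0(d,\beta)$ with the following property. If $x\in\ZZ^d$ and $N=|x|\geq N_0$, then every local model of size $L\leq(\log N)^\beta$ satisfies
$$\Var\sT(0,x)\leq N^{1-c/\log\log N}.$$
\end{thm}

\paragraph{\bf Method}
Cut a slab into $K$ thinner ones. The Efron-Stein inequality for these $K$ slabs is nearly sharp only if the passage time is nearly a sum of independent terms, one per slab. Suppose that it is, and translate the environment parallel to the slabs. If $K$ is a large power of $\log N$, some translation changes the contributions of three separate groups of slabs by a small but definite amount. In the two outer groups, the old and new passage times are strongly correlated, and the van den Berg-Kesten-Reimer inequality forces their geodesics to meet there with positive probability. The geodesics can then exchange their middle parts, which is incompatible with the change in the middle group. So a constant factor is gained each time the width of the slabs is multiplied by $K$.

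The plan of gaining a constant factor at each scale is that of \cite{BSS,AB}, where the gain is obtained by other means. Translations already play a role in \cite{BKS}, and the BK inequality is applied to disjoint geodesics in \cite{BGHH}, among other works. Our preliminary estimates adapt arguments from \cite{K93,Al,DEP}, and the truncation of the Gaussian field follows \cite{MV,D}.
\medskip

\paragraph{\bf Open questions}
\begin{itemize}
\item We do not reach Kesten's bound $|x|^{1-\eps}$. The factor $\log\log|x|$ comes from a pigeonhole argument over the dyadic sizes of the translation, which prevents us from taking $K$ bounded.
\item The question in \cite{D} about polynomially decaying kernels is not settled here. Their truncation has polynomial range, and costs more than we gain.
\end{itemize}

\section{Proof of main results}
\subsection{Proof of the bound for local models}
Fix $\beta$, $x$ and a local model as in Theorem \ref{t:local}. We always assume $N$ large in terms of $d$ and $\beta$, and all $o(1)$ terms are uniform given $d$ and $\beta$. We write $X\lesssim Y$ if $X\leq(\log N)^CY$ with $C=C(d,\beta)$. Set
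$$Z:=\sT(0,x),\quad D:=\lceil N^{1/10}\rceil,\quad h:=3dL^2,\quad K:=\lceil(\log N)^{100}\rceil,\quad s:=\tfrac{41}{40},\quad\delta:=10^{-30}.$$

\subsubsection{Auxiliary results}
By (L3), self-avoiding geodesics between any two vertices $u,v$ exist, and they stay within distance $L^2(|u-v|+2)$ of $u$. Let $\gamma=\gamma(\omega)$ be the first such geodesic from $0$ to $x$, for some fixed ordering of paths. It lies in $\cB_{N^2}$, and both $Z$ and $\gamma$ depend only on the sites of $\cB_{N^2}$.

Our slabs are defined by a linear form $H(u)=p\cdot u$ with $|p|\leq3L$, called the \emph{height}. Points at distance at most $L$ have heights differing by at most $h$. For an interval $I$, let $S_I:=\{z\in\ZZ^d:H(z)\in I\}$. We abbreviate $S_I$ to $I$ in subscripts, and set
$$V_I:=\EE_I[(\Delta_IZ)^2].$$

\begin{defn}
The \emph{layer} of an integer $t$ is $\{u:|H(u)-t|\leq h\}$. We call $t$ \emph{clean} if $\sT(u,v)<D$ for all vertices $u,v$ of $\gamma$ in this layer.
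\end{defn}

The first proposition provides a height along which $\gamma$ seldom backtracks.

\begin{prop}\label{p:geom}
There is $p\in D^{-1}\ZZ^d$ with $|p|\leq3L$ such that $H(x)\geq N/(2L)$ and:
\begin{enumerate}[(i)]
\item $\sum_{t\in\ZZ}\PP[t\text{ is not clean}]\lesssim N^{19/20}$.
\item If $1\leq r\leq\frac{21}{20}$ and $\cI$ is a family of disjoint intervals of the same length $n\geq N^{1/2}$, then $\sum_{I\in\cI}\EE|\Delta_IZ|^{2r}\lesssim Nn^{r-1}$.
\item If no site of $S$ has its height in $[2N^{2/3},H(x)-2N^{2/3}]$, then $\EE(\Delta_SZ)^2\lesssim N^{19/20}$.
\end{enumerate}
\end{prop}

We fix this $p$. The second proposition is the heart of the paper.

\begin{prop}\label{p:gain}
Let $t_0$ and $n\geq N^{1/2}$ be integers, let $t_i=t_0+in$, and suppose that $h<t_0$ and $t_K<H(x)-h$. Put $I=[t_0,t_K)$ and $I_i=[t_{i-1},t_i)$. Fix values of the variables outside $S_I$ for which
\begin{enumerate}[(a)]
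\item $\PP_I[\text{one of $t_0,\dots,t_K$ is not clean}]\leq N^{-1/40}$,
\item $V_I\geq N^{1/4}$,
\item $\sum_{i=1}^K\EE_I|\Delta_{I_i}Z|^{2s}\leq V_I^s/(\log N)^2$.
\end{enumerate}
Then $V_I\leq(1-\delta)\sum_{i=1}^K\EE_IV_{I_i}$.
\end{prop}

Both propositions are proved in Section \ref{s:aux}.

\subsubsection{Proof}
\begin{proof}[Proof of Theorem \ref{t:local}]
Let $n_j=\lceil N^{1/2}\rceil K^j$, and let $m$ be the largest integer with $n_m\leq N^{2/3}$. Then $m\sim\log N/(600\log\log N)$. Averaging over the integers $t_*\in[n_m,2n_m)$ and using Proposition \ref{p:geom}(i), we find one for which
\begin{equation}\label{e:grid}
\sum_{j=0}^m n_j\sum_{t\in t_*+n_j\ZZ}\PP[t\text{ is not clean}]\lesssim N^{19/20}.
\end{equation}
Let $t^*$ be the largest element of $t_*+n_m\ZZ$ not exceeding $H(x)-n_m$. Let $\cI_j$ be the partition of $[t_*,t^*)$ into half-open intervals of length $n_j$, so that $\#\cI_j\lesssim N/n_j$. Define
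$$a_j:=\frac1{Nn_j^{s-1}}\sum_{I\in\cI_j}\EE V_I^s,\qquad b_j:=\frac1{Nn_j^{s-1}}\sum_{I\in\cI_j}\EE|\Delta_IZ|^{2s}.$$
By Jensen's inequality and Proposition \ref{p:geom}(ii), $a_0\leq b_0\lesssim1$.

Let $j<m$ and $I\in\cI_{j+1}$, and let $I_1,\dots,I_K\in\cI_j$ be its subintervals. Let $\mathcal F_i$ be generated by the variables outside $S_{I_{i+1}}\cup\dots\cup S_{I_K}$. Then $\Delta_IZ$ is the sum of the martingale differences $d_i=\EE[\Delta_{I_i}Z\,|\,\mathcal F_i]$, and $\EE[d_i^2\,|\,\mathcal F_{i-1}]\leq\EE[V_{I_i}\,|\,\mathcal F_{i-1}]$. Rosenthal's inequality \eqref{e:ros} and Jensen's inequality give
$$\EE|\Delta_IZ|^{2s}\leq C_0K^{s-1}\sum_i\EE V_{I_i}^s+C_0\sum_i\EE|\Delta_{I_i}Z|^{2s}.$$
Summing over $I$,
\begin{equation}\label{e:b}
b_{j+1}\leq C_0a_j+C_0K^{1-s}b_j.
\end{equation}

Next, let $\mathcal D_I$ be the event that hypothesis (a) of Proposition \ref{p:gain} fails. Either one of the three hypotheses fails or the conclusion holds, so in all cases
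\begin{equation}\label{e:cases}
V_I^s\leq V_I^s\un_{\mathcal D_I}+N^{s/4}+(\log N)^2\sum_i\EE_I|\Delta_{I_i}Z|^{2s}+(1-\delta)K^{s-1}\sum_i\EE_IV_{I_i}^s.
\end{equation}
By Markov's inequality and \eqref{e:grid}, $\sum_{I\in\cI_{j+1}}\PP[\mathcal D_I]\lesssim N^{39/40}/n_{j+1}$. H\"older's inequality and Proposition \ref{p:geom}(ii) with $r=21/20$ then yield
$$\sum_{I\in\cI_{j+1}}\EE[V_I^s\un_{\mathcal D_I}]\leq\Big(\sum_I\EE V_I^{21/20}\Big)^{41/42}\Big(\sum_I\PP[\mathcal D_I]\Big)^{1/42}\lesssim N^{-1/1680}\,Nn_{j+1}^{s-1}.$$
Moreover $N^{s/4}\,\#\cI_{j+1}\lesssim N^{-1/4}\,Nn_{j+1}^{s-1}$, because $n_{j+1}\geq N^{1/2}$. Taking expectations in \eqref{e:cases} and summing, we get
\begin{equation}\label{e:a}
a_{j+1}\leq(1-\delta)a_j+(\log N)^2K^{1-s}b_j+N^{-1/2000}.
\end{equation}

We have $(\log N)^2K^{1-s}\leq(\log N)^{-1/2}$. Hence, by \eqref{e:b} and \eqref{e:a}, the numbers $u_j:=a_j+\frac{\delta}{2C_0}b_j$ satisfy
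$$u_{j+1}\leq(1-\delta/2)u_j+N^{-1/2000}.$$
It follows that $a_m\lesssim e^{-\delta m/2}+N^{-1/2000}\lesssim e^{-\delta m/2}$.

Finally, apply the Efron-Stein inequality to the slabs $S_I$, $I\in\cI_m$, and the complement of their union. By Proposition \ref{p:geom}(iii) and H\"older's inequality,
$$\Var Z\lesssim N^{19/20}+(\#\cI_m)^{1-1/s}\big(Nn_m^{s-1}a_m\big)^{1/s}\lesssim Ne^{-\delta m/(2s)}.$$
This proves the theorem, with $c=\delta/2000$.
\end{proof}

\subsection{Proof of the Gaussian and classical bounds}
We need one more auxiliary result, proved in Section \ref{s:approx}.

\begin{prop}\label{p:approx}
Under the hypotheses of Theorem \ref{t:main} or of Theorem \ref{t:lattice}, there are constants $\beta,C$ with the following property. For every $x\in\ZZ^d$ with $N=|x|$ large, there is a local model of size at most $(\log N)^\beta$, on the same probability space as $T$, such that $\|T(0,x)-\sT(0,x)\|_2\leq C$.
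\end{prop}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:lattice}]
For large $x\in\ZZ^d$ we have $\Var T(0,x)\leq2\Var\sT(0,x)+2C^2$, and Theorem \ref{t:local} applies. Using a shortest deterministic path, we also have in both models
\begin{equation}\label{e:crude}
\|T(u,v)\|_4\leq C|u-v|.
\end{equation}
This takes care of bounded $x$. In the Gaussian case, it also shows that replacing $x$ by a nearest site changes $T(0,x)$ by a bounded amount in $L^2$.
\end{proof}

\section{Proof of auxiliary results}\label{s:aux}
\subsection{Geometry of the geodesic}
The \emph{shadow} of a path is the set of sites within distance $L$ of one of its vertices. By (L2), it determines the weight of the path. We write $\Gamma=\Gamma(\omega)$ for the shadow of $\gamma$.

The \emph{cells} of a geodesic from $u$ to $v$ are the non-empty sets of its vertices $w$ on which $\lfloor\sT(u,w)\rfloor$ takes a given value. There are at most $\sT(u,v)+1$ cells. By (L3) each has diameter at most $2L$, so it contributes $\lesssim1$ sites to the shadow.

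\begin{lem}\label{l:kesten}
\begin{enumerate}[(i)]
\item For $1\leq r\leq2$ and any set $S$ of sites, $\EE|\Delta_SZ|^{2r}\lesssim\EE[\#(\Gamma\cap S)^r]$. In particular $\Var Z\lesssim N$.
\item There is $\Lambda\lesssim1$ such that, with probability at least $1-1/N$, all sites $u,v\in\cB_{N^2}$ satisfy $\sT(u,v)\geq\EE\sT(u,v)-\Lambda|u-v|^{1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a geodesic from $u$ to $v$ and change one variable $\omega_z$. If $z$ is outside the shadow, $\sT(u,v)$ does not increase. Otherwise, let $w,w'$ be the first and last vertices of the geodesic within distance $L$ of $z$. The edges before $w$ and after $w'$ keep their weights, and by (L3) we can reconnect $w$ to $w'$ at cost at most $L(2L+1)\leq3L^2$. So $\sT(u,v)$ increases by at most $3L^2$. Since the shadow always has $\lesssim|u-v|+1$ sites, (ii) follows from Proposition \ref{p:blm} and a union bound.

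For (i), list the sites of $S\cap\cB_{N^2}$ as $z_1,z_2,\dots$, and let $\mathcal F_k$ be generated by $\omega_{z_1},\dots,\omega_{z_k}$ and the variables outside $S$. Then $\Delta_SZ$ is the sum of the martingale differences $d_k=\EE[\Delta_{\{z_k\}}Z\,|\,\mathcal F_k]$. Recall that $\Var X=\EE(X'-X)_+^2$ for an independent copy $X'$ of $X$. The previous paragraph therefore gives
$$|d_k|\leq3L^2,\qquad\EE[d_k^2\,|\,\mathcal F_{k-1}]\leq9L^4\,\PP[z_k\in\Gamma\,|\,\mathcal F_{k-1}].$$
By \eqref{e:ros} and \eqref{e:conv}, $\EE|\Delta_SZ|^{2r}\lesssim\EE[\#(\Gamma\cap S)^r]+\EE[\#(\Gamma\cap S)]$, and the second term is at most the first.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:geom}]
\emph{Step 1: choice of $p$.} Let $g(y)=\EE\sT(0,y)$, a subadditive function on $\ZZ^d$. Minimize $\sum_y\nu_yg(y)$ over non-negative families $(\nu_y)$, indexed by the sites with $|y|\leq D^2$, subject to $\sum_y\nu_yy=x$. This linear program has an optimal solution with at most $d$ non-zero entries. By duality, its value is $p_0\cdot x$ for some $p_0\in\RR^d$ such that $p_0\cdot y\leq g(y)$ whenever $|y|\leq D^2$. Taking coordinate vectors for $\pm y$ gives $|p_0|\leq2L$. Rounding the $\nu_y$ down to integers gives $g(x)\leq p_0\cdot x+L(dD^2+1)$.

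Let $p$ be a point of $D^{-1}\ZZ^d$ nearest to $p_0$. Then $|p|\leq3L$ and
\begin{equation}\label{e:p}
H(y)\leq g(y)+d|y|/D\quad\text{for }|y|\leq D^2,\qquad\qquad\EE Z-H(x)\lesssim N/D.
\end{equation}
As $Z\geq N/L-1$, we get $H(x)\geq N/(2L)$. As $\Var Z\lesssim N$, we also get
\begin{equation}\label{e:defect}
\EE(Z-H(x))_+\lesssim N/D.
\end{equation}

\emph{Step 2: slow arcs.} Work on the event of Lemma \ref{l:kesten}(ii). Consider an arc of $\gamma$ from $u$ to a later vertex $v$, of weight $\sigma=\sT(u,v)$. Recall that $|u-v|\leq L(\sigma+1)$. If $\sigma\leq D^2/(2L)$, we may apply \eqref{e:p} to the difference of sites nearest to $v$ and $u$, and we find $H(v)-H(u)-\sigma\lesssim1+\sqrt\sigma$. Edges of $\gamma$ have weight at most $2L$, so a general arc can be cut into $\lesssim1+\sigma/D^2$ arcs of weight at most $D^2/(2L)$. By the Cauchy-Schwarz inequality, every arc therefore satisfies
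\begin{equation}\label{e:speed}
H(v)-H(u)-\sigma\lesssim1+\sqrt\sigma+\sigma/D.
\end{equation}

Call the arc \emph{slow} if $\sigma\geq D$ and $H(v)-H(u)\leq\sigma/2$. Let $U$ be the number of cells of $\gamma$ that meet a slow arc. Take a minimal family of slow arcs which covers the vertices of all slow arcs, and order it along $\gamma$. By minimality, the arcs of odd rank are pairwise disjoint, and so are those of even rank. A slow arc meets at most $\sigma+2\leq2\sigma$ cells. Hence there are $k\leq Z/D$ disjoint slow arcs of total weight $\Sigma\geq U/4$. Add up the height increments of these arcs and of the $k+1$ complementary arcs, using \eqref{e:speed} for the latter. This gives
$$H(x)-(Z-\Sigma/2)\lesssim k+1+\sqrt{(k+1)Z}+Z/D\lesssim N/\sqrt D.$$
Outside the event we work on, $U\leq Z+1\lesssim N$. With \eqref{e:defect}, we conclude that
\begin{equation}\label{e:U}
\EE U\lesssim N^{19/20}.
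\end{equation}

\emph{Step 3: the three estimates.} If $t$ is not clean, its layer contains both ends of a slow arc, because $2h\leq D/2$. Each cell meets $\lesssim1$ layers, so (i) follows from \eqref{e:U}.

For (ii), let $M_I$ be the number of cells containing a vertex whose height is within $h$ of $I$. Then $\#(\Gamma\cap S_I)\lesssim M_I$, and each cell is counted for at most two $I\in\cI$. If $M_I\geq6n$, the arc between the first and last such vertices has weight at least $M_I-2\geq4n$ and height increment at most $2n$. It is thus slow, and it meets all these $M_I$ cells. Therefore
$$\sum_{I\in\cI}M_I^r\leq2(Z+1)(6n)^{r-1}+2U(Z+1)^{r-1}.$$
Since $r-1\leq1/20$, (ii) follows from \eqref{e:U} and Lemma \ref{l:kesten}(i).

For (iii), a vertex $w$ of $\gamma$ within distance $L$ of $S$ has $H(w)\leq3N^{2/3}$ or $H(w)\geq H(x)-3N^{2/3}$. In the first case, the arc from $0$ to $w$ is slow or has weight at most $6N^{2/3}$. In the second case the same is true of the arc from $w$ to $x$. Thus $\#(\Gamma\cap S)\lesssim U+N^{2/3}$, and we conclude in the same way.
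\end{proof}

\subsection{The gain at one scale}
In this subsection we use the notation of Proposition \ref{p:gain}. The variables outside $S_I$ are fixed, and $\PP$, $\EE$ and $\|\cdot\|_r$ refer to those inside. For $B\subset\{1,\dots,K\}$ we write $S_B=\bigcup_{i\in B}S_{I_i}$ and $\Delta_B=\Delta_{S_B}$. A configuration is \emph{orderly} if $t_0,\dots,t_K$ are all clean.

Let $y_0=(1,0,\dots,0)$ if $p_1=0$, and $y_0=D(p_2,-p_1,0,\dots,0)$ otherwise. This is a non-zero site with $H(y_0)=0$ and $|y_0|\leq3LD$. For $y\in\ZZ y_0$, define
$$(\theta_y\omega)_z=\omega_{z+y}\ \text{ if }z\in S_I,\qquad(\theta_y\omega)_z=\omega_z\ \text{ otherwise}.$$
The map $\theta_y$ permutes the variables inside each slab $S_{I_i}$. It therefore preserves $\PP$ and commutes with every $\Delta_B$. We first give two deterministic constructions.

\begin{lem}\label{l:surgery}
Let $y\in\ZZ y_0$.
\begin{enumerate}[(i)]
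\item If $\omega$ and $\theta_y\omega$ are orderly, then $|Z(\theta_y\omega)-Z(\omega)|\lesssim D+|y|$.
\item Let $B_1,B_2,B_3$ be intervals of $\{2,\dots,K-1\}$, in increasing order and with at least one index between any two. Let $\omega,\omega'$ differ only on $S_{B_2}$, with $\omega$ and $\theta_y\omega'$ orderly. If $\Gamma(\omega)\cap(\Gamma(\theta_y\omega')+y)$ meets both $S_{B_1}$ and $S_{B_3}$, then
$$Z(\omega')+Z(\theta_y\omega)\leq Z(\omega)+Z(\theta_y\omega')+12L^2.$$
\end{enumerate}
\end{lem}

\begin{proof}
Consider an orderly configuration and let $t$ be one of the $t_i$. The geodesic starts below the layer of $t$, ends above it, and cannot jump over it. Let $w_t^-$ and $w_t^+$ be its first and last vertices in the layer. Vertices strictly before $w_t^-$ have height less than $t-h$, and those strictly after $w_t^+$ have height more than $t+h$. So, by (L2),
\begin{equation}\label{e:sides}
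\begin{gathered}
\text{the edges before $w_t^-$ depend only on sites of height $<t$,}\\
\text{the edges after $w_t^+$ depend only on sites of height $>t$,}
\end{gathered}
\end{equation}
and the same is true of their translates by $\pm y$. As $t$ is clean, the vertices between $w_t^-$ and $w_t^+$ are within distance $L(D+1)$ of $w_t^-$. Their heights are therefore within $n/4$ of $t$, and
\begin{equation}\label{e:order}
\text{a vertex of height $<t-n/4$ precedes $w_t^-$; one of height $>t+n/4$ follows $w_t^+$.}
\end{equation}

(i) Keep the arcs of $\gamma(\omega)$ before $w_{t_0}^-$ and after $w_{t_K}^+$, and translate by $-y$ the arc from $w_{t_0}^+$ to $w_{t_K}^-$. By \eqref{e:sides} and (L1), the three resulting arcs have the same weights in $\theta_y\omega$ as the original ones have in $\omega$. The two gaps have length at most $L(D+1)+|y|$. By (L3), $Z(\theta_y\omega)-Z(\omega)\lesssim D+|y|$. The reverse bound is obtained by starting from $\theta_y\omega$ and using $-y$.

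(ii) Let $\gamma=\gamma(\omega)$ and $\gamma'=\gamma(\theta_y\omega')$. There are vertices $u,v$ of $\gamma$ and $u',v'$ of $\gamma'$ such that $u$ and $u'+y$ are within distance $L$ of a common site of $S_{B_1}$, and $v$ and $v'+y$ are within distance $L$ of a common site of $S_{B_3}$.

Apply \eqref{e:order} and \eqref{e:sides} to the two heights $t_i$ which bound $S_{B_2}$. They show that $u$ precedes $v$, and that the two outer arcs of $\gamma$, before $u$ and after $v$, do not depend on $S_{B_2}$. Applied to $t_0$ and $t_K$, they show that the middle arc from $u$ to $v$, as well as its translates by $\pm y$, depends only on $S_I$. The same holds for $\gamma'$. Write
$$Z(\omega)=\tau_{\rm out}+\tau_{\rm mid},\qquad Z(\theta_y\omega')=\tau'_{\rm out}+\tau'_{\rm mid}$$
for the corresponding decompositions of the weights.

In $\omega'$, the outer arcs of $\gamma$ weigh $\tau_{\rm out}$, and the middle arc of $\gamma'$ translated by $y$ weighs $\tau'_{\rm mid}$. The two gaps have length at most $2L$, so $Z(\omega')\leq\tau_{\rm out}+\tau'_{\rm mid}+6L^2$.

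The configuration $\theta_y\omega$ differs from $\theta_y\omega'$ only on $S_{B_2}$. In it, the outer arcs of $\gamma'$ weigh $\tau'_{\rm out}$, and the middle arc of $\gamma$ translated by $-y$ weighs $\tau_{\rm mid}$. So $Z(\theta_y\omega)\leq\tau'_{\rm out}+\tau_{\rm mid}+6L^2$. Adding the two bounds gives (ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:gain}]
Write $V=V_I$ and $\cE=\sum_i\|\Delta_{I_i}Z\|_2^2=\sum_i\EE V_{I_i}$. Suppose for a contradiction that $V>(1-\delta)\cE$. Set $\eta=10^{-10}$ and $\eps=4\sqrt\delta<\eta$.

\emph{Step 1: many nearly additive Gaussian blocks.} Let $Z=\sum_AZ_A$ be the Hoeffding decomposition with respect to the $K$ slabs (Proposition \ref{p:hoeff}), and let $Z_i=Z_{\{i\}}$. Then
\begin{equation}\label{e:rest}
\sum_{\#A\geq2}\#A\,\|Z_A\|_2^2\leq2\sum_{A\neq\emptyset}(\#A-1)\|Z_A\|_2^2=2(\cE-V)\leq2\delta\cE,
\end{equation}
so that $\sum_i\|Z_i\|_2^2\geq(1-2\delta)\cE$. Let $J=\lceil30\log N\rceil$ and $\sigma^2=J^{-1}\sum_i\|Z_i\|_2^2$. We have
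\begin{equation}\label{e:sigma}
2J\sigma^2\geq\cE\geq V\geq N^{1/4}.
\end{equation}
Since $Z_i$ is a conditional expectation of $\Delta_{I_i}Z$, hypothesis (c) gives
\begin{equation}\label{e:lyap}
\sum_i\EE|Z_i/\sigma|^{2s}\leq(2J)^s/(\log N)^2=o(1).
\end{equation}
In particular $\max_i\|Z_i\|_2=o(\sigma)$.

Go through $1,\dots,K$ in order. Skip one index, take the shortest following interval $B$ with $\sum_{i\in B}\|Z_i\|_2^2\geq\sigma^2$, and repeat as long as possible. Discard the last interval obtained. Each round uses a variance $(1+o(1))\sigma^2$, so this produces $(1-o(1))J$ intervals of $\{2,\dots,K-1\}$, no two of them adjacent. We call them \emph{blocks}.

For a block $B$, let $X_B=\sigma^{-1}\sum_{i\in B}Z_i$. It depends only on $S_B$, and its variance lies between $1$ and $1+o(1)$. By \eqref{e:lyap} and Proposition \ref{p:clt}, its distribution function is uniformly within $o(1)$ of the standard normal one.

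The function $\Delta_BZ-\sigma X_B$ is the sum of the $Z_A$ for which $\#A\geq2$ and $A$ meets $B$. By \eqref{e:rest} and \eqref{e:sigma}, $\sum_B\|\sigma^{-1}\Delta_BZ-X_B\|_2^2\leq4\delta J$. Hence all but at most $J/4$ blocks satisfy
\begin{equation}\label{e:add}
\|\sigma^{-1}\Delta_BZ-X_B\|_2\leq\eps.
\end{equation}
We keep only those. There are at least $15\log N$ of them.

\emph{Step 2: one translation for three blocks.} Let $\rho_B(y)=\|X_B-X_B\circ\theta_y\|_2$. The function $\sigma(X_B-X_B\circ\theta_y)$ is an orthogonal projection of $Z-Z\circ\theta_y$. By the martingale decomposition and (c), $\|Z-\EE Z\|_{2s}\leq\sum_i\|\Delta_{I_i}Z\|_{2s}\leq K\sqrt V$. Use Lemma \ref{l:surgery}(i) when $\omega$ and $\theta_{y_0}\omega$ are both orderly, and H\"older's inequality with (a) otherwise. This gives
$$\sigma\rho_B(y_0)\leq\|Z-Z\circ\theta_{y_0}\|_2\lesssim D+\sqrt V\,\big(N^{-1/40}\big)^{\frac12-\frac1{2s}}.$$
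By \eqref{e:sigma}, it follows that $\rho_B(y_0)<\eta$.

On the other hand, $X_B$ depends only on sites of $\cB_{N^2}$. If $|y|>2N^2$, it is independent of $X_B\circ\theta_y$, and $\rho_B(y)\geq\sqrt2$. So the first integer $k$ with $\rho_B(2^ky_0)\geq\eta$ lies in $[1,5\log N]$. Since $\rho_B(2y)\leq2\rho_B(y)$, it satisfies $\rho_B(2^ky_0)\leq2\eta$. By the pigeonhole principle, three blocks $B_1,B_2,B_3$, listed in increasing order, share the same $k$. With $y=2^ky_0$ and $X_a=X_{B_a}$,
\begin{equation}\label{e:three}
\eta\leq\|X_a-X_a\circ\theta_y\|_2\leq2\eta,\qquad a=1,2,3.
\end{equation}

\emph{Step 3: the geodesics meet twice.} Let $\omega'$ be obtained from $\omega$ by resampling the variables of $S_{B_2}$ independently. Put $Y=X_2-X_2\circ\theta_y$, and consider the independent events
$$E_1=\{X_1(\omega)\leq-1\},\qquad E_2=\{Y(\omega')-Y(\omega)\geq\eta\},\qquad E_3=\{X_3(\omega)\leq-1\}.$$
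By Step 1, $\PP[E_1]$ and $\PP[E_3]$ lie in $[0.15,0.16]$. The variable $Y(\omega')-Y(\omega)$ is a sum over $i\in B_2$ of independent centered terms. Its variance is at least $2\eta^2$ by \eqref{e:three}, and the absolute moments of order $2s$ of the terms add up to $o(1)$ by \eqref{e:lyap}. A standard normal variable exceeds $1/\sqrt2$ with probability more than $0.23$, so Proposition \ref{p:clt} gives $\PP[E_2]\geq0.2$. Thus $E=E_1\cap E_2\cap E_3$ has probability at least $0.0045$.

For $a\in\{1,3\}$, let $\mathcal M_a$ be the event that $\Gamma(\omega)\cap(\Gamma(\theta_y\omega')+y)$ meets $S_{B_a}$. Let
$$\xi_a=\sigma^{-1}(\Delta_{B_a}Z)(\omega),\qquad\xi'_a=\sigma^{-1}(\Delta_{B_a}Z)(\theta_y\omega'),$$
and $F_a=\{\xi_a\leq-1\}$, $F'_a=\{\xi'_a\leq-1\}$. Note that $X_a(\theta_y\omega')=X_a(\theta_y\omega)$. By \eqref{e:add} and \eqref{e:three}, both $\xi_a$ and $\xi'_a$ are within $3\eta$ of $X_a(\omega)$ in $L^2$. Also $\PP[|X_a+1|\leq\sqrt\eta]\leq\sqrt\eta$ by the normal approximation. Chebyshev's inequality therefore gives
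\begin{equation}\label{e:close}
\PP[F_a\triangle E_a],\ \PP[F'_a\triangle E_a]\leq\kappa:=\sqrt\eta+9\eta.
\end{equation}

Let $\mathcal G_a$ be generated by the coordinates of $\omega$ and $\omega'$ outside $S_{B_a}$. Given $\mathcal G_a$, the remaining randomness is the product measure on $S_{B_a}$, where $\omega=\omega'$, and only finitely many coordinates matter. The events $F_a$ and $F'_a$ then say that $Z(\omega)$ and $Z(\theta_y\omega')$ do not exceed certain constants.

An upper bound on a passage time is guaranteed by the weight of a single path. So when $F_a$ occurs, it is guaranteed by the coordinates in $\Gamma(\omega)\cap S_{B_a}$. When $F'_a$ occurs, it is guaranteed by those in $(\Gamma(\theta_y\omega')+y)\cap S_{B_a}$. These two sets are disjoint outside $\mathcal M_a$. By Proposition \ref{p:bkr},
$$\PP[(F_a\cap F'_a)\setminus\mathcal M_a\,|\,\mathcal G_a]\leq\PP[F_a\,|\,\mathcal G_a]\ \PP[F'_a\,|\,\mathcal G_a].$$
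As $E_a$ is independent of $\mathcal G_a$, \eqref{e:close} shows that each factor on the right is within $\kappa$ of the constant $\PP[E_a]$ in $L^1$. Since $E_2\cap E_3\in\mathcal G_1$, we obtain
$$\PP[E\setminus\mathcal M_1]\leq2\kappa+\EE\big[\un_{E_2\cap E_3}\,\PP[F_1\,|\,\mathcal G_1]\,\PP[F'_1\,|\,\mathcal G_1]\big]\leq4\kappa+\PP[E_1]\,\PP[E].$$
The same holds with the indices $1$ and $3$ exchanged. Hence
\begin{equation}\label{e:lower}
\PP[E\cap\mathcal M_1\cap\mathcal M_3]\geq0.68\cdot0.0045-8\kappa>0.002.
\end{equation}

\emph{Step 4: contradiction.} Let $G=Z-Z\circ\theta_y$. By \eqref{e:add}, $\|\sigma^{-1}\Delta_{B_2}G-Y\|_2\leq2\eps$. Moreover $G-\Delta_{B_2}G$ takes the same value at $\omega$ and $\omega'$. So the variable
$$Q:=Y(\omega')-Y(\omega)-\sigma^{-1}\big(G(\omega')-G(\omega)\big)$$
satisfies $\|Q\|_2\leq4\eps$.

Suppose that $E\cap\mathcal M_1\cap\mathcal M_3$ occurs and that $\omega$ and $\theta_y\omega'$ are orderly. Lemma \ref{l:surgery}(ii) then says that $G(\omega')-G(\omega)\leq12L^2$. By the definition of $E_2$ and \eqref{e:sigma}, $Q\geq\eta-12L^2/\sigma\geq\eta/2$. Consequently, by (a) and Chebyshev's inequality,
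$$\PP[E\cap\mathcal M_1\cap\mathcal M_3]\leq2N^{-1/40}+64\eps^2/\eta^2<0.001.$$
This contradicts \eqref{e:lower}.
\end{proof}

\subsection{Comparison with local models}\label{s:approx}
The lower bound in (L3) must hold in every configuration. We arrange this by penalizing the places where it could fail.

\begin{lem}\label{l:repair}
Consider a graph and variables as in Definition \ref{d:local}, such that any two vertices $u,v$ are joined by a path of at most $d(|u-v|+1)$ edges. Let $L_1\geq1$, and let $\tau^0_e\in[0,L_1]$ be weights satisfying \textup{(L1)}, and \textup{(L2)} with $L_1$ in place of $L$. Call a vertex $u$ \emph{fast} if a path of $\tau^0$-weight less than $1$ joins it to a vertex at distance at least $L_1$. Then
$$\tau_e:=\tau^0_e+\un\{e\text{ has a fast end}\}$$
defines a local model of size $L=2d(L_1+1)$.
\end{lem}

\begin{proof}
Stopping paths when they first reach distance $L_1$, we see that whether $u$ is fast depends only on the sites within $2L_1+1$ of $u$. This gives (L2). Property (L1) and the upper bound in (L3) are immediate. A path whose ends are at distance at least $L_1$ has $\tau$-weight at least $1$, whether or not its first vertex is fast. Any path from $u$ to $v$ contains at least $|u-v|/(L_1+1)-1$ consecutive such subpaths, which gives the lower bound.
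\end{proof}

In the two proofs below, $\cB=\cB_{N^2}$, and $T^{\cB}$ is the passage time restricted to paths in $\cB$. An event is \emph{overwhelming} if its complement has probability $O(N^{-k})$ for every $k$. By \eqref{e:crude}, (L3) and the Cauchy-Schwarz inequality, it suffices to bound $T(0,x)-\sT(0,x)$ in $L^2$ on an overwhelming event. Constants $C$ do not depend on $x$.

\begin{proof}[Proof of Proposition \ref{p:approx}, Gaussian case]
Let $\eps=N^{-d-4}$ and $R=\lceil(\log N)^{2/\alpha}\rceil$.

\emph{Step 1: lowering the level.} Let $\varphi=2(\int q)^{-1}\un_{\cB_{2N^2}}$. Since $q\in L^1$, we have $q\star\varphi\geq1$ on $\cB$ for $N$ large. Also $\|\varphi\|_{L^2}\leq CN^d$. Let $\Phi$ be a non-decreasing functional of the field in $\cB$, with values in $[0,1]$. By Proposition \ref{p:gauss}(ii),
\begin{equation}\label{e:cm}
\EE\,\Phi(f-3\eps)\geq\EE\,\Phi\big(q\star(W-3\eps\varphi)\big)\geq\EE\,\Phi(f)-CN^{-4}.
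\end{equation}

\emph{Step 2: finite range and finitely many values.} The fields
$$g_z(u)=\int_{z+[0,1)^d}q(z+u-w)\,W(dw),\qquad z\in\ZZ^d,$$
are i.i.d., and $f(u)=\sum_zg_z(u-z)$. By Assumption \ref{a:field}(a) and Proposition \ref{p:gauss}(i), they have continuous versions with locally integrable suprema. Moreover, the supremum of $|g_0|$ over a unit cube at distance at least $t+1$ from $0$ has mean at most $Ce^{-t^\alpha}$.

The space $\mathcal C(\cB_R)$ is separable, so there is a Borel map $\pi$ from it to itself, with finite image, such that $\EE\sup_{\cB_R}|g_0-\pi(g_0)|\leq e^{-N}$. Put
$$\omega_z=\pi(g_z|_{\cB_R}),\qquad\tilde f(u)=\sum_{z:\,|u-z|\leq R}\omega_z(u-z),\qquad\rho=\psi\big(\min(\tilde f+\ell-2\eps,\ \log N)\big).$$
Summing over unit cubes, we see that $\EE\sup_\cB|f-\tilde f|$ decays faster than any power of $N$. By Markov's inequality and Proposition \ref{p:gauss}(i), the event that $|f-\tilde f|\leq\eps$ and $f+\ell\leq\log N$ throughout $\cB$ is overwhelming. On it, with $L_0=1+\psi(\log N)$,
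\begin{equation}\label{e:sandwich}
\psi(f+\ell-3\eps)\leq\rho\leq\psi(f+\ell-\eps)\leq\psi(f+\ell)\leq L_0\qquad\text{on }\cB.
\end{equation}

\emph{Step 3: long paths are costly.} Let $k=\lceil(\log N)^2\rceil$ and $L_1=dL_0R(k+2)$. We claim that the following event is overwhelming:
\begin{equation}\label{e:peierls}
\text{every path from a point $u\in\cB$ to distance $L_1$ from $u$ has }\textstyle\int\rho\geq1.
\end{equation}
Call $z\in R\ZZ^d$ \emph{open} if some path inside $z+\cB_{\lambda R}$ joins $z+\cB_R$ to $z+\partial\cB_{\lambda R}$ and has $\int\rho<1$. This event depends only on the sites within $(\lambda+1)R$ of $z$. Its probability $\zeta$ does not depend on $z$, and tends to $0$ by \eqref{e:sandwich}, \eqref{e:cm} and Condition \ref{c:cross}.

Suppose that a path violates \eqref{e:peierls}. As $L_1>2\lambda R$, every $z\in R\ZZ^d$ such that $z+\cB_{R/2}$ meets the path is open. So there is a chain of $k$ distinct open points, starting in $\cB_{N^2+R}$, with consecutive points at distance $R$. Any chain of $k$ distinct points contains at least $k/(4\lambda+5)^d$ points whose states are independent. The probability that an open chain exists is therefore at most $CN^{2d}3^{dk}\zeta^{k/(4\lambda+5)^d}\leq CN^{2d}2^{-k}$. This proves the claim.

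When \eqref{e:sandwich} and \eqref{e:peierls} hold, a path from $0$ which leaves $\cB$ has $\int\psi(f+\ell)\geq\lfloor N^2/L_1\rfloor$, while the segment $[0,x]$ costs at most $dL_0N$. Then $T(0,x)=T^\cB(0,x)$.

\emph{Step 4: the model.} Join any two points of $M^{-1}\ZZ^d$ at distance at most $1$ by a straight edge $e$, and set $\tau^0_e=\int_e\rho$. Lemma \ref{l:repair} gives a local model. Its size does not depend on $M$, and is at most a fixed power of $\log N$.

To choose $M$, let $T_M$ be the least value of $\int\psi(f+\ell-\eps)$ over the paths of this graph from $0$ to $x$ inside $\cB$. Take any piecewise affine path from $0$ to $x$ in $\cB$, cut it into segments of length at most $1/2$, and round their ends to $M^{-1}\ZZ^d$. As $M\to\infty$, the lengths of the segments converge, and the values of $f$ at corresponding points eventually differ by at most $\eps$. Since $\psi$ is non-decreasing, $\limsup_MT_M\leq T^\cB(0,x)$ almost surely. We fix $M$ such that $T_M\leq T^\cB(0,x)+1$ with probability at least $1-e^{-N}$.

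Suppose that this inequality, \eqref{e:sandwich} and \eqref{e:peierls} all hold, which is an overwhelming event. No vertex of $\cB$ is fast, so $\tau=\tau^0$ inside $\cB$. Recall also that the geodesic of the local model stays in $\cB$. Let $Y=\min(T^\cB(0,x),N^2)$, and let $Y'$ be the same quantity for the field $f-3\eps$. Then
$$Y'\leq\sT(0,x)\leq T_M\leq Y+1,\qquad T(0,x)=Y.$$
We always have $0\leq Y-Y'\leq N^2$, and \eqref{e:cm} applied to $Y/N^2$ gives $\EE[Y-Y']\leq CN^{-2}$. So $\EE(Y-Y')^2\leq C$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:approx}, classical case]
Let $\eps=N^{-2d-1}$, $L_0=(\log N)^{2/\alpha}$ and $L_1=L_0+(\log N)^2$. Let $\tau^0_e$ be $\min(t_e,L_0)$, rounded up to a multiple of $\eps$. Let $\omega_z$ list these values for the $d$ edges leaving $z$ in the positive directions, and apply Lemma \ref{l:repair}.

By the moment assumption and Proposition \ref{p:k86}, the following event is overwhelming: $t_e\leq L_0$ for all edges of $\cB_{2N^2}$, and every path from a point $u\in\cB$ to distance at least $L_1$ from $u$ has time at least $1$. On this event no vertex of $\cB$ is fast, so $t_e\leq\tau_e\leq t_e+\eps$ inside $\cB$. As above, $T(0,x)=T^\cB(0,x)$. Since $\cB$ contains at most $1/\eps$ edges, we get $|T(0,x)-\sT(0,x)|\leq1$.
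\end{proof}

\section{Appendix}
\subsection{Independent variables and martingales}

\begin{prop}[Hoeffding decomposition, see \cite{ES}]\label{p:hoeff}
A square integrable function $X$ of $K$ independent variables has an orthogonal decomposition $X=\sum_{A\subset\{1,\dots,K\}}X_A$, where $X_A$ depends only on the variables of $A$ and has mean zero in each of them. Consequently $\Delta_BX=\sum_{A\cap B\neq\emptyset}X_A$, and the Efron-Stein inequality holds:
$$\Var X=\sum_{A\neq\emptyset}\|X_A\|_2^2\leq\sum_A\#A\,\|X_A\|_2^2=\sum_i\|\Delta_{\{i\}}X\|_2^2.$$
\end{prop}

\begin{prop}[{\cite[Theorem 21.1 and Lemma 16.1]{Bu}}]
There is a universal $C_0\geq1$ such that, for $1\leq r\leq2$, any martingale differences $d_k$ for a filtration $(\mathcal F_k)$, and any non-negative variables $\zeta_k$,
\begin{align}
\EE\Big|\sum_kd_k\Big|^{2r}&\leq C_0\,\EE\Big(\sum_k\EE[d_k^2\,|\,\mathcal F_{k-1}]\Big)^r+C_0\sum_k\EE|d_k|^{2r},\label{e:ros}\\
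\EE\Big(\sum_k\EE[\zeta_k\,|\,\mathcal F_{k-1}]\Big)^r&\leq C_0\,\EE\Big(\sum_k\zeta_k\Big)^r.\label{e:conv}
\end{align}
\end{prop}

\begin{prop}[{\cite[Theorem 6.7]{BLM}}, applied to $-X$]\label{p:blm}
Let $X$ be a function of finitely many independent variables, and let $X^{(i)}$ be its supremum over the $i$-th one. If $\sum_i(X^{(i)}-X)^2\leq v$ for a constant $v$, then $\PP[X<\EE X-t]\leq e^{-t^2/(2v)}$ for all $t>0$.
\end{prop}

\begin{prop}[van den Berg-Kesten-Reimer inequality \cite{BK,Re}]\label{p:bkr}
Consider a finite product of finite probability spaces. A set $S$ of coordinates \emph{guarantees} an event $F$ at $\omega$ if every configuration equal to $\omega$ on $S$ belongs to $F$. The probability that two events $F,F'$ are guaranteed by two disjoint sets is at most $\PP[F]\,\PP[F']$.
\end{prop}

\begin{prop}[Lyapunov's theorem, see {\cite[Chapter V]{Pe}}]\label{p:clt}
Let $2<r\leq3$, and let $\zeta_i$ be independent centered variables with $\sum_i\EE\zeta_i^2=1$. The distribution function of $\sum_i\zeta_i$ is uniformly within $C_r\sum_i\EE|\zeta_i|^r$ of the standard normal one.
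\end{prop}

\subsection{Gaussian fields and lattice paths}

\begin{prop}[see \cite{AT,Ja}]\label{p:gauss}
\begin{enumerate}[(i)]
\item (Dudley, Borell-TIS.) Let $g$ be a centered Gaussian field on a unit cube, with $\|g(u)\|_2\leq m$ and $\|g(u)-g(v)\|_2\leq m|u-v|$. Then $g$ has a continuous version, $\EE\sup|g|\leq C_dm$, and $\PP[\sup g>(C_d+t)m]\leq e^{-t^2/2}$ for $t>0$.
\item (Cameron-Martin.) For $\varphi\in L^2(\RR^d)$, the total variation distance between the laws of $W$ and $W+\varphi$ is at most $\|\varphi\|_{L^2}$.
\end{enumerate}
\end{prop}

\begin{prop}[{\cite[Proposition 5.8]{K86}}]\label{p:k86}
In classical FPP with $\PP[t_e=0]<p_c(d)$, there are $a,b,C>0$ such that, for every $k$, the probability that some self-avoiding path from $0$ with at least $k$ edges has time less than $ak$ is at most $Ce^{-bk}$.
\end{prop}

\end{document}
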